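\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmM}{Theorem M}
\newtheorem*{corC}{Corollary C}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\F}_p}\newcommand{\Vb}{\overline V}
\newcommand{\bA}{\mathbf A}\newcommand{\bB}{\mathbf B}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}\newcommand{\w}{\mathsf w}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dep}{dep}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Wr}{Wr}\DeclareMathOperator{\ex}{ex}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
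\title[Exact congruences in large slope]{Exact congruences between crystalline representations of large slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The reduction modulo $p$ of the crystalline representation $V_{k,a}$ does not depend on $a$ once the slope $v(a)$ is large. We study the same question modulo all powers of $p$. For every prime, including $p=2$, and every weight, we find the largest disc $v(a)>s$ of constant reduction, and we show that on it $V_{k,a}$ and $V_{k,a'}$ are congruent modulo $p^{-s}(a-a')$. For $p>3$ and $p+1\nmid k-1$ we replace $s$ in this congruence by an explicit integer $t\le s$. The resulting congruence is exact for all $k<p^{p-1}$, and for all $k$ outside a set of upper density less than $3p^{1-p}$. For these weights the exact threshold for constancy modulo $p^n$ is $\max\{s,t+n\}$, for every $n$.
\end{abstract}
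\maketitle

\section{Introduction}

\subsection{Motivation}
Fix a prime $p$, and normalize the valuation by $v(p)=1$. Gouv\^ea \cite{Gou} observed that eigenforms of weight $k$ and level prime to $p$ almost always satisfy $v(a_p)\le\frac{k-1}{p+1}$. There is a local reason for this: modulo $p$, a form of larger slope looks at $p$ like a form with $a_p=0$. This article asks exactly where that resemblance begins, and to what $p$-adic precision it holds.

\subsection{Galois representations}
Let $k\ge2$ and $v(a)>0$. Let $V_{k,a}$ be the crystalline representation of $G_{\Q_p}$ such that $D_{\rm cris}(V_{k,a}^*)$ has a basis with $\varphi e_1=p^{k-1}e_2$ and $\varphi e_2=-e_1+ae_2$, filtration jumps $0$ and $k-1$, and $e_1\in\mathrm{Fil}^{k-1}$. Write $\Vb_{k,a}$ for its semi-simplified reduction. If $p+1\nmid k-1$, then $\Vb_{k,0}=\operatorname{ind}(\omega_2^{k-1})$ is irreducible.

\begin{theorem}\label{old}
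We have $\Vb_{k,a}\cong\Vb_{k,0}$ in each of the following cases:
\begin{itemize}
\item $v(a)>\lfloor\frac{k-2}{p-1}\rfloor$ \textup{(Berger--Li--Zhu \cite{BLZ})};
\item $v(a)>\lfloor\frac{k-1}{p}\rfloor$ \textup{(Bergdall--Levin \cite{BL})};
\item $p>3$, $p+1\nmid k-1$ and $v(a)>\lfloor\frac{k-1}{p+1}\rfloor+\lfloor\log_p(k-1)\rfloor$ \textup{(Arsovski \cite{Ars})}.
\end{itemize}
\end{theorem}

For $p\ge11$, Liu--Truong--Xiao--Zhao \cite{LTXZ} determined the slopes of the crystalline lifts of a very generic reducible representation, and bounded them by $\lfloor\frac{k-1}{p+1}\rfloor$. Wang \cite{Wan} extended their ghost theorem beyond the generic case. Rozensztajn \cite{Roz} studied the shape of the locus with a given reduction and computed examples. As for higher powers of $p$, the families in \cite{BLZ} give congruences on the disc considered there. For odd $p$, Torti \cite{Tor} proved a congruence modulo $p^n$ when $v(a-a')\ge2v(a)+n+\sum_{i\ge0}\lfloor\frac{k-1}{p^i(p-1)}\rfloor$.

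\subsection{Main results of this article}
Write $h=k-1=(p+1)m+r$ with $0\le r\le p$. Put $b(j)=j-v\binom hj$, which is $-\infty$ unless $0\le j\le h$. For integers $M>m$ put
\[ n_M=(p+1)M-h,\qquad M^*=h-pM, \]
and define
\begin{equation}\label{defs}
s=\max\Big\{b(m),\ \max_{M>m}\tfrac12\big(b(M)+b(M^*)\big)\Big\}.
\end{equation}
We call $k$ \emph{resonant} if $s>b(m)$.

Suppose for a moment that $p>3$ and $r\ne0$. Call $M$ \emph{deep} if $2\le n_M\le\max\{2,p^{v(M)}\}$. Then $n_M<h$ and $p+1\nmid n_M$, so we can define recursively
\begin{equation}\label{deft}
t=t(h)=\max\Big\{b(m),\ \max_{M\text{ deep}}\big(b(M^*)+t(n_M)\big)\Big\}.
\end{equation}
Unwound, this is a maximum over chains $h=h_0,h_1,\dots,h_l$ of length $l\ge0$, where each $h_{i+1}$ is the number $n_M$ of a deep index $M$ for $h_i$. We call $k$ \emph{nondegenerate} in either of two cases:
\begin{itemize}
\item only one chain attains the maximum;
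\item $r\notin\{1,p\}$, and for some parity exactly one chain with length of that parity attains it.
\end{itemize}

Finally, put
\[ \dep(a,a')=\min_{\sigma\in G_{\Q_p}}v\big(\tr(\sigma|V_{k,a})-\tr(\sigma|V_{k,a'})\big). \]
When the reductions are irreducible, Carayol's theorem \cite{Car} says that this is the largest $n$ for which stable lattices in the two representations are isomorphic modulo $p^n$.

\begin{thmM}
Let $p$ be any prime, let $k\ge2$, and let $v(a),v(a')>s$.
\begin{enumerate}
\item We have $\Vb_{k,a}\cong\Vb_{k,0}$. If $s>0$, then $\Vb_{k,a_0}\not\cong\Vb_{k,0}$ for some $a_0$ with $v(a_0)=s$.
\item There are stable lattices in $V_{k,a}$ and $V_{k,a'}$ that are isomorphic modulo $p^{-s}(a-a')$. If $k$ is not resonant, then $\dep(a,a')=v(a-a')-s$.
\item If $p>3$ and $p+1\nmid k-1$, then
\[ \dep(a,a')\ge v(a-a')-t, \]
with equality if $k$ is nondegenerate.
\end{enumerate}
\end{thmM}

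\begin{corC}
\textup{(1)} Suppose that $k$ is nondegenerate, or that $k$ is not resonant and $t:=s$. For every rational $n>0$, the infimum of the $c\ge0$ such that $v(a)>c$ implies $\dep(a,0)\ge n$ is $\max\{s,t+n\}$.

\textup{(2)} Let $p+1\nmid k-1$, and consider the fixed-determinant crystalline deformation ring of $\Vb_{k,0}$ in weight $k$. Its component through $V_{k,0}$ is formally smooth over $\Z_p$ if and only if $k$ is not resonant. In that case it is $\Z_p[[p^{-s}a]]$.
\end{corC}

By lemma~\ref{size}, $m-\lfloor\log_ph\rfloor\le s\le m$. So the true correction to $\lfloor\frac{k-1}{p+1}\rfloor$ has the opposite sign to the one in theorem~\ref{old}. The same lemma shows that degenerate weights exceed $p^{p-1}$ and have upper density less than $3p^{1-p}$.

For $p=5$ and $k=26,28,30$ we get $(s,t)=(2,2),(3,2),(4,4)$; compare the examples in \cite{Roz}. For $p=2$ and $k=4,5,6$ we get $s=1,\frac12,1$, in agreement with \cite{BV}. If $h=(p+1)p^w-n$ with $n\ge2$ fixed and $w$ large, then $s-t=\frac{n-1}2-t(n)$. So the representations on the whole maximal disc can be congruent modulo an arbitrarily high power of $p$.

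We do not determine $\dep$ exactly in two cases: degenerate weights, and resonant weights with $p\le3$ or $p+1\mid k-1$. There we prove part (1) and the stated lower bounds.

The proof realizes $V_{k,a}$ as the kernel of an operator $\varphi\pm\varphi^{-1}-a\theta^h$ on a period ring. The element $\theta$ is a two-sided version of the ratio of infinite products used in \cite{BLZ,BL}. We treat $a\theta^h$ as a perturbation, in the spirit of Kedlaya's approximation arguments \cite{Ked}, but for norms built from the numbers $b(j)$. For part (3) we approximate $\theta^h$ by the much smaller powers $\theta^{n_M}$ and remove these by a Birkhoff factorization. The idea of studying the locus of constant reduction through Kisin's deformation rings is Rozensztajn's \cite{Roz}.

\subsection{Organization}
Section~\ref{secdef} sets up the operator and the norms. Section~\ref{secgen} proves general facts about them, and section~\ref{secpro} proves the main results. All estimates on the numbers $b(j)$, and the construction of the norms, are in section~\ref{seccom}, which is elementary.

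\section{Definitions}\label{secdef}

\subsection{Notation}
Fix $\sqrt p$. Put $\epsilon=(-1)^h$, $S=2s-2b(m)$ and $T=p^{-s}a$. For $0\le j\le h$ put
\[ d_j=(p+1)j-h,\qquad c_j=2b(j)-2s. \]
Thus $d_M=n_M$ and $d_{M^*}=-pn_M$. We extend scalars from $\Q_p$ to a finite extension $E$ without comment, using tensor product norms.

\subsection{Period rings}
Let $C^\flat$ be the tilt of $\mathbb C_p$, let $\mathfrak m^\flat$ be its maximal ideal, and let $\bA=W(\cO_{C^\flat})$. Choose $p^\flat$ together with compatible rational powers. Put $u^e=[(p^\flat)^{e/(p+1)}]$ and $z=u^{p+1}$. An element of $\bA[1/pz]$ is uniquely a sum $\sum_ip^iu^{e_i}[x_i]$, over a set of integers $i$, with units $x_i$. For $R>0$ its valuation $v_R$ is $\min(i+Re_i/(p+1))$.

Let $\bB_I$ be the completion for the $v_R$ with $R$ in a compact interval $I$. We use these facts from \cite{FF}. The $\bB_I$ are domains with closed ideals, they have injective restriction maps, and they glue. Frobenius maps $\bB_I$ isomorphically to $\bB_{I/p}$. The invariants of $\varphi^n$ in $\varprojlim\bB_I$ are $\Q_{p^n}$. Put
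\[ \cA=\bB_{[1/p,p]},\qquad\cB=\bB_{[1,1]}. \]

The module $\cQ=W(C^\flat)/W(\mathfrak m^\flat)$ is $p$-adically complete and torsion-free, and $\cQ/p=C^\flat/\mathfrak m^\flat\supset\Fb$. The natural map $q:\bA[1/pz]\to\cQ[1/p]$ satisfies
\begin{equation}\label{qbound} v(qf)\ge v_R(f). \end{equation}
So it extends compatibly to all $\bB_I$. It is $\bA$-linear and commutes with $\varphi$ and $G_{\Q_p}$.

By successive approximation, choose $\mu\in z^{1/(p^2-1)}+p\bA$ with $\varphi^2\mu=(z-p)\mu$, and write $\mu=z^{1/(p^2-1)}\nu$. Put
\[ \lambda=\mu\prod_{i\ge0}(1-z^{p^{2i}}/p),\qquad\theta=\lambda/\varphi\lambda,\qquad\alpha=u^{p(p+1)}/p,\qquad\beta=pu^{-(p+1)/p}. \]
Then $\varphi^2\lambda=-p\lambda$ and $\theta\,\varphi\theta=-1/p$. For $I\subset(1/p,p)$ we have, in $\bB_I$,
\[ \theta=u^{-1}(1-z/p)\,U,\qquad U=\frac{\nu}{\varphi^{-1}\nu}\,(1-\beta)^{-1}\prod_{i\ge1}(1-z^{p^i}/p)^{(-1)^i}. \]
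Consequently
\begin{equation}\label{expand}
p^s\theta^h=U^h\sum_{j=0}^h\gamma_j\,p^{-c_j/2}u^{d_j},\qquad\gamma_j\in\Z_p^\times.
\end{equation}
Both $\nu$ and $\varphi^{-1}\nu$ lie in $1+\beta u^e\bA$ for some $e>0$. So $U^h-1$ is a limit of elements of the ideal $(\alpha,\beta)$ of $\bA[\alpha,\beta]$. Put $\varsigma=2$ if $p=2$ and $h$ is even, and $\varsigma=1$ otherwise. Squaring shows that $U^h-1$ is also a limit of elements of the ideal $(\alpha^\varsigma,\beta^\varsigma,u)$ of $\bA[\alpha^\varsigma,\beta^\varsigma]$.

In $\cA$, the element $\lambda$ generates the Galois-stable ideal $(z-p)$. So $\sigma\lambda/\lambda$ is a $\varphi^2$-invariant unit of valuation $0$, and it lies in $\Z_{p^2}^\times$. We use the twisted action $\sigma*g=(\sigma\lambda/\lambda)^h\sigma g$ on $\cA$ and $\cQ$. Define
\[ L_a=\varphi+\epsilon\varphi^{-1}-a\theta^h:\cA\to\cB. \]
We have $V_{k,a}=\{G\in\mathrm{Fil}^hB^+_{\rm cris}:\varphi^2G-a\varphi G+p^hG=0\}$. Such a $G$ lies in $\bigcap\varphi^nB^+_{\rm cris}\subset\cA$. Hence $G\mapsto G/\lambda^h$ is an equivariant injection
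\begin{equation}\label{inj} V_{k,a}\hookrightarrow\ker L_a. \end{equation}
The space $V_0=\ker L_0=\Q_{p^4}^{\varphi^2=-\epsilon}$ has dimension $2$. Let $\Lambda_0=V_0\cap\Z_{p^4}$.

\subsection{Gauges}
Put $F(e)=\max\{pe,e/p\}$. A \emph{gauge} is a nondecreasing function $\omega:\mathbb R\to\mathbb R$ such that $\omega(0)=0$, the function $\omega(e)-\min\{e,e/p\}$ is bounded, and for all $e$ and $j$
\begin{gather}
\omega(F(e+d_j))\ge\omega(e)+c_j,\tag{G1}\\
\omega(e+\varsigma p(p+1))\ge\omega(e)+2\varsigma,\qquad\omega\big(e-\varsigma\tfrac{p+1}p\big)\ge\omega(e)-2\varsigma.\tag{G2}
\end{gather}
On $\bA[1/pz]$ define $\w=\min(2i+\omega(e_i))$ and $\w'=\min(2i+\omega(F(e_i)))$. Since $\omega$ is nondecreasing, $\{\w\ge c\}$ is the $\bA$-module generated by the $p^iu^e$ with $2i+\omega(e)\ge c$, and similarly for $\w'$. So both are Galois-invariant ultrametric norms, written additively. Comparing slopes gives
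\begin{equation}\label{compare}
2\min\{v_{1/p},v_p\}-O(1)\le\w\le2v_1+O(1),\qquad\w'\ge2v_1-O(1).
\end{equation}
Hence $\w$ extends continuously to $\cA$, and $\w'$ to $\cB$. The next result is proved in section~\ref{seccom}.

\begin{proposition}\label{gauge}
A gauge exists. If $k$ is resonant, it can be chosen continuous, strictly increasing, piecewise linear over $\Q$, and with $\omega(px)=-\omega(-x)$ for $x\ge0$. Moreover there is then an $M$ such that $n=n_M$ satisfies $c_M=-c_{M^*}=n-1=2\omega(pn/2)$, and one of the following holds.
\begin{enumerate}
\item[(I)] At $e=-n/2$ and $e=pn/2$, all the inequalities \textup{(G1)} and \textup{(G2)} are strict, except \textup{(G1)} for $(e,j)=(-n/2,M)$ and $(pn/2,M^*)$.
\item[(II)] We have $n=2$, the inequalities \textup{(G2)} are strict at $e=0$, and $M$ is the only index with $c_M+c_{M^*}=0$.
\end{enumerate}
\end{proposition}

We fix such a gauge.

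\section{General results about the operators $L_a$}\label{secgen}

On $V_0$ we have $\w=2v$. By Hahn--Banach there is a projection $\pr:\cA\to V_0$ that does not decrease $\w$.

\begin{lemma}\label{solve}
The map $L_0:\ker\pr\to\cB$ has a continuous inverse, and $\w(L_0^{-1}f)\ge\w'(f)$. On $\cQ$, the map $L_0$ is surjective with kernel $\Lambda_0$.
\end{lemma}

\begin{proof}
The map $L_0:u^{F(e)}\bA\to u^e\bA$ is surjective modulo $p$, by the Newton polygon of $y^p+\epsilon y^{1/p}=x$. So it is surjective. Apply this to each term of $f\in\bA[1/pz]$. We get a preimage $g$ with $\w(g)\ge\w'(f)$ and $v_{1/p}(g),v_p(g)\ge v_1(f)$. Replace $g$ by $g-\pr g$ and extend by continuity. The last claim can be checked modulo $p$, where it is clear.
\end{proof}

Put $K_0=L_0^{-1}\circ\theta^h$ and $K=p^sK_0$, so that $L_a=L_0(1-TK)$.

\begin{proposition}\label{family}
We have $\w(Kg)\ge\w(g)$. The series
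\[ \rho(\sigma)=\sum_{i\ge0}T^i\,\pr\circ(\sigma*)\circ K^i|_{V_0} \]
has coefficients in $\operatorname{End}(\Lambda_0)\otimes\Z_p[\sqrt p]$, and for $v(a)>s$ it is a representation isomorphic to $V_{k,a}$.
\end{proposition}

\begin{proof}
By (G2), multiplication by $\bA[\alpha^\varsigma,\beta^\varsigma]$ does not decrease $\w$. So \eqref{expand} and (G1) give $\w'(p^s\theta^hg)\ge\w(g)$, and the first claim follows from lemma~\ref{solve}.

The operator $K$ is continuous from $v_1$ to the topology of $\cA$. By \eqref{compare}, its powers are therefore uniformly bounded on $\cA$. So $1-TK$ is invertible for $v(T)>0$, and $\pr$ maps $\ker L_a=(1-TK)^{-1}V_0$ isomorphically to $V_0$. In particular \eqref{inj} is bijective; note that $s\ge0$ by lemma~\ref{size}. Transporting the Galois action to $V_0$ gives $\rho$. Its coefficients are integral because they do not decrease $\w$.
\end{proof}

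\begin{lemma}\label{deriv}
Let $t_0\in\Z$ be such that $q(p^{t_0}\theta^h)\in\cQ$, and let $\Theta\in C^\flat/\mathfrak m^\flat$ be the reduction of this element. Then $\frac d{da}\tr\rho(\sigma)|_{a=0}$ has valuation at least $-t_0$ for all $\sigma$. Equality holds for some $\sigma$ in each of these cases:
\begin{enumerate}
\item $r=0$ and $\Theta\in\F_p^\times$;
\item $r\ne0$ and $\Theta$ is a finite sum $\sum\gamma_eu^{-e}$, with $\gamma_e\in\F_p^\times$ and integers $e>0$, in which some class in $\Q_{>0}/p^{2\Z}$ contains exactly one exponent $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a linear map $Y:\Lambda_0\to\cQ$ with $L_0Yg=q(p^{t_0}\theta^h)g$. It differs from $p^{t_0}qK_0$ by an endomorphism of $V_0$. So, with $\varepsilon^2=0$, the elements $g+\varepsilon Yg$ span a stable $\Z_p[\varepsilon]$-lattice in the specialization of $\rho$ at $a=p^{t_0}\varepsilon$. This proves the bound.

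Reduce this lattice modulo $p$. Let $H\subset G_{\Q_p}$ be the subgroup that fixes $\Fb$ and $\varpi=(p^\flat)^{1/(p^2-1)}$. An element that fixes $\varpi$ has $\sigma\lambda/\lambda\equiv1\bmod p$.

(1) The reduction lies in $\Fb[\varepsilon]$. Let $\sigma$ fix $\varpi$ and act as $\varphi$ on $\Fb$. On the reduction it satisfies $\sigma^2-\varepsilon\Theta\sigma+\epsilon=0$, and it is not scalar modulo $\varepsilon$. So its trace is $\varepsilon\Theta$.

(2) By Carayol's theorem it is enough to show that the reduction is a nontrivial deformation of $\Lambda_0/p$. Suppose it is trivial. Then $H$ fixes $Yg$, where we take $0\ne g\in\Lambda_0/p$. As $L_0$ is bijective on $\mathfrak m^\flat$, the element $Yg$ lifts uniquely to a solution $y\in C^\flat$ of $y^p+\epsilon y^{1/p}=g\sum\gamma_eu^{-e}$. Thus $y\in(C^\flat)^H=\Fb((\varpi^{1/p^\infty}))$, so $y$ has finitely many terms of negative exponent. Among those in a given class modulo $p^{2\Z}$, the two extreme ones produce two distinct terms of $y^p+\epsilon y^{1/p}$ that do not cancel. This contradicts the hypothesis.
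\end{proof}

For $\tau\in\frac12\Z$ put $\gr=\{\w\ge\tau\}/\{\w>\tau\}$, formed in $\cA\otimes\Q_p(\sqrt p)$. This is an $\F_p$-vector space on which $K$ and $\pr$ act.

\begin{proposition}\label{closed}
Suppose that $s>0$ and that $\Vb_{k,a}\cong\Vb_{k,0}$ on the closed disc $\mathbb D=\{v(a)\ge s\}$. Then:
\begin{enumerate}
\item for each $\sigma$, the valuation of $\tr(\sigma|V_{k,a})-\tr(\sigma|V_{k,0})$ has a positive lower bound on $\mathbb D$;
\item the finite-dimensional subspaces $\cZ\subset\gr$ with $K\cZ=\cZ$ have bounded dimension.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an affinoid family over $\mathbb D$.} Put $\cO=\Z_p[\sqrt p]$. By Kisin \cite[\S\S2.5, 2.7, 3.3]{Kis}, the framed crystalline lifts of $\Vb_{k,0}$ with the weights and determinant of $V_{k,0}$ are the points of the generic fibre of a reduced, flat, complete local Noetherian $\cO$-algebra $\mathcal R$. The trace of Frobenius is an element $\pi\in\mathcal R[1/p]$, and the completed local rings of $\mathcal R[1/p]$ classify framed crystalline deformations with that determinant. Such a deformation of $V_{k,a}$ is given by a lift of $a$ and a basis. So $\pi$ is smooth over $\mathbb D$. Its image contains $\mathbb D$, because over a large enough field $V_{k,a}$ has a lattice with semi-simple reduction.

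Consider a component of $\mathcal R$ that meets $\pi^{-1}\mathbb D$. It is finite over some $\cO[[x_1,\dots,x_d]]$. Let $\sum_I\Phi_I(\pi)x^I$ be the minimal polynomial of $\pi$, scaled to be integral. The polynomials $\Phi_I$ have no common zero, as $\pi$ is not constant. They have bounded degree, so for some $N$ those with $|I|\le N$ span all of them over $\cO$. Put
\[ \delta(a)=|\Phi_0(a)|\big/\max_{|I|\le N}|\Phi_I(a)|. \]
If $a$ is in the image of the component, then $\delta(a)<1$. Conversely, if $\delta(a)\le c<1$ with $c\in p^\Q$, then $a$ has a preimage with all $|x_i|\le c^{1/N}$.

Cover $\mathbb D$ by finitely many rational subdomains, on each of which the minimum of the functions $\delta$ is the absolute value of an analytic function. The maximum principle bounds this minimum by some $c<1$. So an affinoid subdomain $\cY$ of the generic fibre maps smoothly onto $\mathbb D$. The maximum principle on $\cY$ gives (1).

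\emph{Step 2: solving $L_ag=f$ on $\cY$.} Put $\Wr(g,g')=g\varphi g'-g'\varphi g$. For $g,g'\in\ker L_a$ we have $\varphi^{-1}\Wr=\epsilon\Wr$. So $\Wr(g,g')\in E\iota$, where $\iota\in\Q_{p^2}^\times$ is fixed with $\varphi\iota=\epsilon\iota$. For a basis $g_1,g_2$ of $V_{k,a}$, the comparison isomorphism shows that $W=\Wr(g_1,g_2)\ne0$. The identity $Wg=\Wr(g_1,g)g_2-\Wr(g_2,g)g_1$ then shows that \eqref{inj} is bijective for all $a\in\mathbb D$.

As in lemma~\ref{solve}, $1-\epsilon\varphi^{-1}:\bB_{[1/p,1]}\to\cB$ has a continuous section. Given $f\in\cB$, solve $f_i-\epsilon\varphi^{-1}f_i=g_if$. Then
\[ (f_1g_2-f_2g_1)/W\ \text{ on }[1/p,1],\qquad\epsilon\big(\varphi^{-1}(f_1)g_2-\varphi^{-1}(f_2)g_1\big)/W\ \text{ on }[1,p] \]
glue to a solution of $L_ag=f$.

By \cite[Th\'eor\`eme C]{BC}, $D_{\rm cris}$ of a pointwise crystalline family with bounded weights over a reduced affinoid is locally free and commutes with specialization. Replace $\cY$ by the disjoint union of a finite affinoid cover on which $\mathrm{Fil}^h$ is free. A generator gives periods in $\cA\widehat\otimes\cO(\cY)$, up to a power of Fontaine's cyclotomic period. Closed subspaces of $\cA$ are complemented, so divisibility by an element of $\cA$ can be tested at the points of $\cY$. Thus $g_1$ and $g_2$ can be chosen in $\cA\widehat\otimes\cO(\cY)$. Then $W/\iota\in\cO(\cY)^\times$, and our solution of $L_ag=f$ is analytic on $\cY$ too.

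\emph{Step 3: a determinant.} Lift a basis of $\cZ=K\cZ$ to $y_1,\dots,y_N\in\ker\pr$. Choose linear forms $\ell_i$ with $\ell_i(y_j)=\delta_{ij}$ and $2v(\ell_ig)\ge\w(g)-\tau$. Let $\ell_{N+1},\ell_{N+2}$ be the coordinates of $\pr$. For $a\in\mathbb D$, choose $g_j$ with $L_ag_j=L_0y_j$ for $j\le N$, and a basis $g_{N+1},g_{N+2}$ of $\ker L_a$. The number
\[ \Delta_\cZ(a)=\iota\,\det(\ell_ig_j)/\Wr(g_{N+1},g_{N+2}) \]
does not depend on the choice of the $g_j$, and it is analytic on $\cY$. Since $\cY\times_{\mathbb D}\cY$ is reduced, faithfully flat descent for affinoids \cite{BG} shows that it is analytic on $\mathbb D$.

For $v(T)>0$ we may take $g_j=(1-TK)^{-1}y_j\in\ker\pr$. Hence $\Delta_\cZ/\Delta_0$ is an integral power series with reduction $\det(1-TK|\cZ)^{-1}$. Rescale so that $\Delta_0$ has Gauss norm $1$. Then $\overline\Delta_0=\overline\Delta_\cZ\det(1-TK|\cZ)$ in $\F_p[T]$, so $\dim\cZ\le\deg\overline\Delta_0$.
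\end{proof}

\section{Proofs}\label{secpro}

Proposition~\ref{family} gives the first assertions of parts (1) and (2) of theorem~M. The next four subsections prove the rest.

\subsection{If $k$ is not resonant, then $s$ is optimal modulo every power of $p$}\label{sub1}
We first compute $q(p^s\theta^h)$, for any $k$. By \eqref{expand}, $p^s\theta^h$ is a sum of terms in $p^{-c/2}u^d\bA$, where
\[ (d,c)=\big(d_j+ip(p+1)-l\tfrac{p+1}p,\ c_j+2i-2l\big),\qquad i,l\ge0. \]
Only the terms with $d\le0\le c$ can contribute anything of valuation $\le0$. We use lemma~\ref{moves}.

If $j>m$, then $d_j>0$ and $d_j\ge c_j$. As $d-c$ increases strictly with $i$ and $l$, there is no such term.

If $j\le m$ and $i=0$, we must have $j=m$, $l=0$ and $S=0$.

If $j\le m$ and $i\ge1$, then $d/p-c\ge-1+i(p-1)+l$. This forces $p=2$ and $(d_j,c_j)=(-6,-2)$. So $r=0$ and $B(m+1)=S$, in the notation of section~\ref{seccom}. By \eqref{fB}, $B(m+1)=2v(m+1)-2-2v\binom m2$, which is never $0$. So $k$ is resonant. We conclude:
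\begin{equation}\label{lead}
q(p^s\theta^h)\ \text{reduces to}\ \begin{cases}\gamma_mu^{-r}&\text{if $k$ is not resonant},\\0&\text{if $k$ is resonant and }r\ne0.\end{cases}
\end{equation}

Let $k$ be non-resonant. By lemma~\ref{deriv}, some $\tr\rho(\sigma)\in\Z_p[[T]]$ has a unit linear coefficient. It is therefore an isometry on $v(T)>0$, so $\dep(a,a')=v(a-a')-s$. Letting $v(a)\to s$, we see that conclusion (1) of proposition~\ref{closed} fails. So if $s>0$, the reduction is not constant on $\mathbb D$.

\subsection{If $k$ is resonant, then the reduction changes on $v(a)=s$}\label{sub2}
Take $M$ and $n$ as in proposition~\ref{gauge}, and put $\tau=\omega(-n/2)$. Call $e$ a \emph{node} if $\omega(e)\in\tau+\Z$. Since $\omega$ is strictly increasing, $\gr$ is the direct sum of one copy of $\Fb$ for each node. Write $\langle\zeta,e\rangle$ for the class of $p^{(\tau-\omega(e))/2}[\zeta]u^e$. On this class, $L_0$ acts as $\epsilon\varphi^{-1}$ if $e>0$, and as $\varphi$ if $e<0$. We show that conclusion (2) of proposition~\ref{closed} fails.

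In case (I), consider the $\zeta$ for which $\pr$ kills $\langle\zeta,-n/2\rangle$ and $\langle\zeta^p,pn/2\rangle$. They form a subspace of finite codimension in $\Fb$. For such $\zeta$, strictness gives
\[ K\langle\zeta,-n/2\rangle=\epsilon\gamma_M\langle\zeta^p,pn/2\rangle,\qquad K\langle\zeta^p,pn/2\rangle=\gamma_{M^*}\langle\zeta,-n/2\rangle. \]
This yields subspaces $\cZ$ of unbounded dimension.

In case (II) we have $\tau=-\frac12$, so $\pr$ is zero on $\gr$. The factor $(\nu/\varphi^{-1}\nu)^h$ of $U^h$ acts trivially on $\gr$. The rest of \eqref{expand} is a sum of monomials $\gamma p^{-c/2}u^d$ with $\gamma\in\Z_p$ and $c$ odd. Each pair $(d,c)$ satisfies (G1), and does so strictly at $e=0$ unless it comes from the constant term of $U^h$. Also $c\le\min\{d,d/p\}+O(1)$, so (G1) is strict for large $|e|$.

Thus $K$ acts on $\gr$ by a matrix over $\F_p[\varphi^{\pm1}]$ with finitely many nonzero entries. An entry with target $e$ is an $\F_p$-multiple of $\varphi^{\operatorname{sgn}e}$. The matrix exchanges the nodes with $\omega\in\tau+2\Z$ and the other nodes. Let $\Phi\in\F_p[\varphi^{\pm1}]$ be the trace of $K^2$ on the first class.

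The constant term of $\Phi$ is a sum, over pairs of nodes $-x<0<px'$, of the product of the two entries that link them. These entries come from monomials with pairs $(x+x',c)$ and $(-p(x+x'),-c)$. By the symmetry of $\omega$, both satisfy (G1) with equality at $e=0$. So they are among the $(d_j,c_j)$, and (II) forces $x+x'=2$. Hence $x=x'=1$, and the constant term is $\epsilon\gamma_M\gamma_{M^*}\ne0$.

For $p\nmid N$, restrict $K$ to the vectors with entries in $\F_{p^N}$, supported on the finitely many nodes involved. The eigenvalues of $\varphi$ on $\F_{p^N}$ are the $N$th roots of unity, and $\Phi$ vanishes at no more than four of them. So $K$ has at least $N-4$ nonzero eigenvalues, counted with multiplicity. Again $\dim\cZ$ is unbounded.

\subsection{If $p>3$ and $r\ne0$, then $\theta^h$ is approximated by the $\theta^{n_M}$}\label{sub3}
Put $R_0=\frac{p+1}{2p}$. Then $v_{R_0}(\theta)=v_{pR_0}(\theta)=-\frac12$ and $v_1(\theta)=-\frac1{p+1}$. Write $\ex_R=2v_R+2b(m)$.

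\begin{lemma}\label{approx}
There are a decomposition $\theta^h=\Theta_-+\Theta_+$ in $\bB_{[R_0,pR_0]}$ and numbers $X_M,Y_M\in\Q$ such that, in $\bB_{[R_0,R_0]}$,
\[ \Theta_-=\sum_{M\text{ deep}}X_M\varphi(\theta^{n_M})+\cE_-,\qquad\varphi\Theta_+=\sum_{M\text{ deep}}Y_M\theta^{n_M}+\cE_+, \]
with the following properties.
\begin{enumerate}
\item $\ex_{R_0}(\cE_\pm)\ge\pm1-\frac1p$.
\item $q\cE_-\equiv\binom hm(-p)^{-m}u^{-r}\bmod p^{1-b(m)}\cQ$.
\item $v(Y_M)=n_M-b(M)$. If $n_M=2$ and $p\mid m$, then $v(X_M)>v(Y_M)-1=-b(m)$. Otherwise $v(X_M)=v(Y_M)-1=-b(M^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=m+i$ and $n=n_M$. Put $\xi=-z/p$, $\eta=1/\xi$, $\kappa=(h-m)\binom hm$, and
\[ \Psi=(1+\xi)^{-h}\sum_{j\le m}\tbinom hj\xi^j,\qquad Z=\frac\xi{(1+\xi)^{p+1}}=\frac{\eta^p}{(1+\eta)^{p+1}}. \]
Let $\Theta_-=\theta^h\Psi$. We have
\begin{gather*}
d\Psi=-\kappa\,\xi^m(1+\xi)^{-h-1}d\xi=\kappa\,\eta^{h-m-1}(1+\eta)^{-h-1}d\eta,\\
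\theta^hZ^M=(-p)^{-M}\theta^{-n}U^{(p+1)M}.
\end{gather*}
For $R\in\{R_0,pR_0\}$ we have $\ex_R(\kappa\theta^hZ^M)=2v(h-m)+n-2i$. This is at least $0$ if $M$ is deep. If $M$ is not deep, it is at least $2v(M)+1$: use $i\le(n+5)/6$, or $h-m=pM$ when $n=1$. For $\frac2{p+1}\le R\le pR_0$ we have $v_R(U-1)\ge\frac{p-1}{2p}>\frac1{p-1}$, so
\begin{equation}\label{UM} v_R(U^{(p+1)M}-1)\ge v(M)+v_R(U-1). \end{equation}

\emph{Expansion in $\xi$.} Taking the residue of $Z^{-M}d\Psi$ gives
\[ 1-\Psi=\sum_{M>m}\kappa_MZ^M,\qquad\kappa_M=\frac\kappa M\binom{n-1}{i-1}. \]
Put $Y_M=(-p)^{n-M}\kappa_M$. The estimates above, at $R=pR_0$, prove (1) for $\cE_+$. For deep $M$, the identity $\binom hM=\frac\kappa M\binom{pM-n+i-1}{i-1}/\binom{M-1}{i-1}$ shows that $v(\kappa_M)=v\binom hM$.

\emph{Expansion in $\eta$.} There is a unique expansion
\[ \Psi=\sum_{M>m}\kappa'_MZ^M+\sum_{N\ge h-m,\ p\nmid N}e_N\eta^N. \]
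The residue of $Z^{-M}d\Psi$ gives $p\kappa'_M-\kappa_M\in\sum_{N<pM}e_N\Z$. The coefficients of $d\Psi$ give $e_N\in\kappa\Z_p+\sum_{pM<N}M\kappa'_M\Z_p$. By induction,
\[ e_N\in\kappa p^{m-\lfloor N/p\rfloor}\Z_p,\qquad\kappa'_M-\kappa_M/p\in\kappa p^{-i}\Z_p. \]
If $n=2$, then $\kappa'_M=-(h+1)\kappa_M/p$, and we put $X_M=-(h+1)Y_M/p$; note that $h+1\equiv m\bmod p$. Otherwise we put $X_M=Y_M/p$. Now (3) follows from \eqref{fAB}.

For an exponent $N$ (with $N=pM$ for the terms indexed by $M$), put $l=N-(h-m)$ and $l'=l+\frac r{p+1}$. For $R<1$ we have $\ex_R(\binom hm\theta^h\eta^N)=2l-2Rl'$. The error $\cE_-$ has three kinds of terms.
\begin{enumerate}
\item[(a)] The terms $e_N\theta^h\eta^N$. Here $e_N\in\binom hmp^{-c}\Z_p$ for an integer $c\ge0$, with $l+r>pc$ if $r<p$ and $l>pc$ if $r=p$. So $\ex_{R_0}\ge l(1-\frac1p)-\frac rp-2c\ge-1-\frac1p$.
\item[(b)] The terms $(\kappa_M/p)\theta^hZ^M$ for $M$ not deep, and $(\kappa'_M-\kappa_M/p)\theta^hZ^M$ for $n\ne2$. Both have $\ex_{R_0}\ge-1$; for the second, use $2v(h-m)+n-4i\ge-1$.
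\item[(c)] For deep $M$, the terms containing $U^{(p+1)M}-1$. By \eqref{UM}, they have $\ex_{R_0}\ge-1-\frac1p$.
\end{enumerate}
This proves (1).

For (2), pass to $R_1=\frac2{p+1}$, where $\eta$ and $U-1$ have valuation at least $\frac{p-1}{p+1}$. Each bound improves by $l'\frac{(p-1)^2}{p(p+1)}$, so it becomes positive if $l'\ge\frac52$. The remaining terms with $l\ge1$ are those in (a) with $c=0$, and the one in (c) with $n=2$. They have $\ex_{R_1}\ge2\frac{p-1}{p+1}-\frac{8p}{(p+1)^2}>0$. The same bound holds for the difference between the term with $l=0$ and $\binom hm(-p)^{-m}u^{-r}$. Now apply \eqref{qbound}.
\end{proof}

Apply $q$ to lemma~\ref{approx} and induct on $h$. We find that $q(p^t\theta^h)\in\cQ$ and
\begin{equation}\label{chains}
q(p^t\theta^h)\equiv\sum\gamma\,u^{-p^lr_l}\pmod p.
\end{equation}
The sum is over the chains that attain the maximum \eqref{deft}. Each $\gamma$ is in $\F_p^\times$, the integer $l$ is the length of the chain, and $r_l$ is $r$ for even $l$ and $p+1-r$ for odd $l$.

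\subsection{If $p>3$ and $r\ne0$, then $\tr\rho$ is constant modulo $p^{s-t}$}\label{sub4}
Put $D=2(s-t)\le S$. By lemma~\ref{size} we may assume that $k$ is resonant and $D\ge1$.

\emph{The case $D\le2$.} Here $p^{D/2}$ is a uniformizer of $\Q_p(p^s)$. Let $g\in\Lambda_0$. Since $\w(K^ig)\ge0$ and $\omega(e)<0$ for $e<0$, the element $qK^ig$ is integral and reduces into $\Fb$. So $g\mapsto\sum T^iqK^ig$ embeds $\rho\bmod p^{D/2}$ in $\Fb[[T]]$, where inertia acts through a group of order prime to $p$. Such a deformation of $\operatorname{ind}(\omega_2^h)$ is induced from an unramified twist of $\omega_2^h$. It is therefore determined by its determinant, and so it is constant.

\emph{The case $D\ge3$.} Fix $a$ with $v(a)>s$, and let $0\ne g\in\ker L_a$. Put $x=a\Theta_-$ and $y=a\varphi\Theta_+$. The element $\varphi g-xg$ on $[R_0,1]$ and the element $a\Theta_+g-\epsilon\varphi^{-1}g$ on $[1,pR_0]$ glue to some $g'$. At $R_0$, the column $\mathbf g=(g,g')$ satisfies
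\[ \varphi\mathbf g=G(x,y)J\mathbf g,\qquad G(x,y)=\mat10y1\mat1{-\epsilon x}01,\qquad J=\mat01{-\epsilon}0. \]
For deep $M$ put $x_M=aX_M\varphi(\theta^{n_M})$ and $y_M=aY_M\theta^{n_M}$. These are scalar multiples of $\theta^{-n_M}$ and $\theta^{n_M}$. Put $\delta_M=n_M-1-c_M$, which is at least $0$ by lemma~\ref{moves}. By lemma~\ref{approx}(3),
\[ 2v_{R_0}(x_M/T)\ge\delta_M-1,\qquad2v_{R_0}(y_M/T)\ge\delta_M+1, \]
and
\begin{equation}\label{loss} \delta_M+n_M-1\ge D+2t(n_M)\ge D. \end{equation}

Working order by order in $T$, factor
\[ G\Big(\sum x_M,\sum y_M\Big)=G_-G_0G_+. \]
Here $G_0$ is free of $\theta$, while $G_--1$ and $G_+-1$ involve only negative and only positive powers of $\theta$. All three factors have determinant $1$. Their entries are series over $\Z$ in the $x_M$ and $y_M$. In each monomial, the number of $x$'s minus the number of $y$'s is $0$ on the diagonal, $1$ above it and $-1$ below it. So the series converge.

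Take a nonconstant monomial, let $M$ be the least index in it, and put $n=n_M$. Every larger deep index $M_1$ has $M_1-M<p^{v(M_1)}$, so it is congruent to $M$ modulo $p^{v(M)}$. Hence the exponent of $\theta$ in the monomial is, modulo $(p+1)p^{v(M)}\ge3n$, equal to $0$ on the diagonal and to $\pm n$ off it. In particular $G_0$ is diagonal and integral.

Call $f$ \emph{small at $R$} if $v_R(f)>D/4$ and $v(qf)\ge D/2$. By \eqref{qbound}, sums and products of small elements are small.

We claim that $G_+-1$ and $\varphi^{-1}G_--1$ are small at $1$. Each of their monomials has the form $\gamma\theta^j$, with $2v(\gamma)\ge\delta_M-1+j$ and with $j=n$ or $j\ge2n$. By \eqref{loss},
\[ 2v_1(\gamma\theta^j)\ge\delta_M-1+\tfrac23n\ge\tfrac13(2D-1)>D/2. \]
If $j=n$, then $2v(q(\gamma\theta^j))\ge\delta_M-1+n-2t(n)\ge D$, by \eqref{chains} for $\theta^n$. If $j\ge2n$, then already $2v_1(\gamma\theta^j)\ge\delta_M-1+n\ge D$. This proves the claim.

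Write $G(x,y)=G_-G_0(1+\Delta)G_+$. We claim that $\Delta$ is small at $R_0$. By lemma~\ref{approx}(1), the coefficient of each $T^i$ in $\Delta$ has $2v_{R_0}\ge S-\frac1p$ on the diagonal, and $2v_{R_0}\ge S-1-\frac1p>D/2$ off it. On the diagonal, $2v\circ q$ takes integer values, so it is at least $S$. Off the diagonal only odd $i$ occur, and $\Delta$ is a series in $a$ defined over $\Q_p$. So there $2v\circ q$ takes values in $S+2\Z$, and again it is at least $S$. This proves the second claim.

Now put $\mathbf h=G_+J\mathbf g$ on $[R_0,1]$ and $\mathbf h'=(\varphi^{-1}G_-)^{-1}\mathbf g$ on $[1,pR_0]$. Consider the operator
\[ \mathcal L(\mathbf h,\mathbf h')=\big(\mathbf h-J\mathbf h'\ \text{at }1,\quad\varphi\mathbf h'-G_0\mathbf h\ \text{at }R_0\big). \]
By the two claims, our pair satisfies
\begin{equation}\label{small}
\mathcal L(\mathbf h,\mathbf h')=(\Delta'\mathbf h',\,G_0\Delta\mathbf h)\quad\text{with $\Delta'$ and $\Delta$ small.}
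\end{equation}
A diagonal integral matrix conjugates $G_0J$ to $J$, and $J$ is $\varphi$-conjugate to $1$ over $W(\Fb)$. So $\mathcal L$ is isometric to two copies of $(f,f')\mapsto(f-f',\varphi f'-f)$. The map $\varphi-1:u^{\max\{e,e/p\}}\bA\to u^e\bA$ is surjective. As in lemma~\ref{solve}, it follows that every element has an $\mathcal L$-preimage of no larger norm. The kernel of $\mathcal L$ has entries in $V_0$.

So, after scaling $g$, the pair $(\mathbf h,\mathbf h')$ is an element of $\ker\mathcal L$ of valuation $0$, plus an error of valuation greater than $D/4$. Substitute this in the right side of \eqref{small}. We get $q\mathcal L(\mathbf h,\mathbf h')\equiv0$, and in the same way $q\mathbf g\equiv q\mathbf h'$, modulo $p^{D/2}$. Since $(G_0J)^2=-\epsilon$, it follows that $L_0qg\equiv0\bmod p^{D/2}$. Also $v(qg)=0$.

Thus $q$ embeds $\ker L_a$ equivariantly in $E\otimes\cQ$. By lemma~\ref{solve}, the integral elements of the image coincide with $\cO_E\otimes\Lambda_0$ modulo $p^{D/2}$. Hence $\dep(a,0)\ge s-t$ for all $a$ with $v(a)>s$, as required.

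\begin{proof}[Proof of theorem M]
Parts (1) and (2) follow from proposition~\ref{family} and subsections~\ref{sub1} and~\ref{sub2}.

By subsection~\ref{sub4}, the nonconstant coefficients of $\tr\rho(\sigma)$, as a series in $T$, are divisible by $p^{s-t}$. This gives the inequality in (3). The exponents in \eqref{chains} for even and for odd $l$ lie in different classes modulo $p^{2\Z}$ unless $r\in\{1,p\}$. So if $k$ is nondegenerate, lemma~\ref{deriv}(2) applies with $t_0=t$. Some linear coefficient then has valuation exactly $s-t$, which gives equality.
\end{proof}

\begin{proof}[Proof of corollary C]
Part (1) is immediate from theorem M.

The ring in (2) is generated by traces. By \cite{Kis} it has dimension $2$ and regular generic fibre. If $k$ is not resonant, then $\rho$ maps it to $\Z_p[[T]]$, surjectively by subsection~\ref{sub1}. This identifies the component.

Conversely, let the component be $\Z_p[[x]]$, with $V_{k,0}$ at $x=0$. The function $a(x)$ is injective on the open unit disc. So its image is the disc $v(a)>s'$, where $s'=v(\frac{da}{dx}(0))$. Theorem M(1) gives $s'\ge s$. Some trace has a unit derivative in $x$, hence a derivative in $a$ of valuation $-s'\le-s$. By \eqref{lead} and lemma~\ref{deriv}, $k$ is not resonant.
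\end{proof}

\section{Combinatorics}\label{seccom}

Throughout, $M=m+i$, $n=n_M$ and $w=v(M)$. Put
\[ A(M)=2b(M)-2b(m)-n+1,\qquad B(M)=2b(M^*)-2b(m)+n-1, \]
and $C=\max\{A,B\}$. So $S=\max\{0,\max_{M>m}\frac12(A+B)\}$, and
\begin{equation}\label{cAB} c_M=n-1+A(M)-S,\qquad c_{M^*}=1-n+B(M)-S. \end{equation}
Call $M$ \emph{balanced} if $A(M)=B(M)$. Let $0<l\le i$, and put $A(m)=r+1$. Taking ratios of binomial coefficients gives, for $M\le h$,
\begin{align}
A(M)&=A(M-l)-(p-1)l+2v\tbinom Ml-2v\tbinom{pM-n+l}l,\label{fA}\\
B(M)&=r-1-(p-1)i+2v\tbinom{pM}{pi-r}-2v\tbinom m{pi-r},\label{fB}\\
A(M)-B(M)&=2v\tbinom{M-1}{n-1}-2v\tbinom{pM-1}{n-1}.\label{fAB}
\end{align}
In the same way, using $v\binom{pM}{pl}=v\binom Ml$, we get for $X\in\{A,B,C\}$ and $l<i$
\begin{equation}\label{step} X(M)\le X(M-l)-(p-1)l+2v\tbinom Ml. \end{equation}
Recall that $v\binom Ml=w-v(l)$ for $0<l\le p^w$. Call $M$ a \emph{record} if $C(M)\ge1$ and $C(M)\ge C(M')$ for all $m<M'<M$.

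\begin{lemma}\label{records}
A record has $i\le p^w$, and is of one of the following types:
\begin{enumerate}
\item[(a)] $2\le n\le p^w$, and $M$ is balanced;
\item[(b)] $w=0$, $n=2$, $A(M)=1$ and $B(M)=1-2v(m)$;
\item[(c)] $p^w=2$, $n=4$, $A(M)=1$ and $B(M)<0$;
\item[(d)] $(p^w,n)$ is $(3,6)$ or $(4,8)$, $n_{m+1}=2$, and $C(M)=A(m+1)=B(m+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $l=p^w$ in \eqref{step} shows that $i\le p^w$. If $n=1$, then $C(M)=0$. If $2\le n\le p^w$, then \eqref{fAB} gives (a). So assume that $n>p^w$.

Suppose that $pi\le p^w$. Then $n\le p^{w+1}$, so $C(M)=A(M)$ by \eqref{fAB}. Put $l=n-p^w\le i-r$. Then \eqref{fA} gives $A(M)<A(M-l)$. If $l<i$, this contradicts the record property. If $l=i$, then $r=0$ and $A(M)<1$, which is also a contradiction.

So $pi>p^w$. If $w\ge1$, then \eqref{step} with $l=p^{w-1}$ gives $p^w\le4$, and $l=2$ excludes $p^w=i=3$. Five pairs $(p^w,i)$ remain.
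\begin{itemize}
\item $(1,1)$. If $r=0$, then $C(M)\le-p$. If $0<r<p$, then $A(M)=r+2-p$ and $B(M)=A(M)-2v\binom m{p-r}$. This gives (b).
\item $(2,2)$. Here $4\mid m$, so $B(M)<0$ by \eqref{fB}, and $A(M)\le r-1$. This gives (c).
\item $(3,2)$ and $(4,3)$. By \eqref{step}, $C(M)\le C(m+1)$. So $m+1$ is a record, of type (b) with $3\nmid m$, or of type (a) with $v(m+1)=1$. This gives (d).
\item $(4,4)$. Here $A(M)\le r-3<0$ and $B(M)\le B(M-2)<0$, so this does not occur.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{moves}
\textup{(1)} If $k$ is resonant, then $\max C=S$. If not, then $B\le0$ and $A\le0$, except that $A(M)=1$ may hold at a record of type \textup{(b)} or \textup{(c)}.

\textup{(2)} Let $0\le j\le m$, and let $j+l$ be the least integer $\ge j$ that is $m$ or some $M^*$. Then $c_j\le c_{j+l}-2l$. If $\varsigma=2$, $l=1$ and $j+1=M^*$, then $c_j\le c_{j+1}-4$.

\textup{(3)} For $j\le m$ we have $c_j\le1+d_j/p$. Also $c_j\le0$, with equality only if $j=m$ and $S=0$.
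\end{lemma}

\begin{proof}
(1) We may assume that $\max C\ge1$, so that the maximizers are records. If one of them is balanced, then $S=\max C$. Otherwise all are of type (b) or (c) with $B<0$. Then $A+B\le0$ everywhere, and $S=0$.

(2) We have $b(j')-b(j'-1)=1+v(j')-v(h-j'+1)$. The last term vanishes for $j<j'\le j+l$.

(3) This follows from (1), (2), \eqref{cAB} and $c_m=-S$.
\end{proof}

\begin{lemma}\label{size}
We have $\max\{0,m-\lfloor\log_ph\rfloor\}\le s\le m$. Let $p>3$ and $r\ne0$. Then $0\le t\le s$, with $t=s$ exactly when $k$ is not resonant. The degenerate weights exceed $p^{p-1}$ and have upper density less than $3p^{1-p}$.
\end{lemma}

\begin{proof}
The lower bounds on $s$ follow from $c_0\le0$ and Kummer's theorem. For the upper bound, $b(M)+b(M^*)\le2m+r-(p-1)i\le2m$ unless $n=1$, and then $b(M)=b(M^*)=b(m)$.

For $p>3$, Kummer's theorem gives $t\ge b(m)\ge0$. By induction, $t(n)\le\lfloor\frac n{p+1}\rfloor=i-1<\frac{n-1}2$ for deep $M$. So $b(M^*)+t(n)<s$ by lemma~\ref{moves}(1). This proves the claims about $t$.

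If $k$ is degenerate, then some deep $M$ with $n\ge p$ has $b(M^*)+t(n)\ge b(m)$. Since $b(M^*)-b(m)\le i+w-n+1$, we get $w\ge n-2i\ge p-2$. Hence $h\ge pM\ge p^{p-1}$ and $h\equiv-n\bmod(p+1)p^{n-2i}$. The densities of these classes, for $n\ge p$ and $p+1\nmid n$, sum to less than $3p^{1-p}$. Only $O(\log X)$ of them occur for $h\le X$.
\end{proof}

It remains to prove proposition~\ref{gauge}. We call $j>m$ an \emph{up move} of length $d_j$, and $j\le m$ a \emph{down move} of length $-d_j/p$. So $M$ and $M^*$ both have length $n_M$, and lowering $j\le m$ by one adds $1+\frac1p$ to the length. Below, $\ell$ is the length of the move $j$.

\begin{proof}[Proof of proposition \ref{gauge} when $k$ is not resonant]
All $c_j$ are even. Take a nondecreasing sequence $x_i=2i-1+\delta_i\ge1$, for $i\ge1$, with $\delta_i$ bounded. Let $\omega$ be the right-continuous step function with $\omega(0)=0$ that jumps by $2$ at each $-x_i$ and each $px_i$.

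It suffices to test (G1) at the jumps. Up moves with $c_j\le0$ impose nothing. With $|c_j|=2\gamma$, the other moves require
\begin{align*}
\text{up:}\quad&x_i+x_{\gamma+1-i}\le\ell\quad(i\le\gamma),&&x_{i+\gamma}-px_i\le\ell\quad(i\ge1),\\
\text{down:}\quad&x_i+x_{\gamma+1-i}\ge\ell\quad(i\le\gamma),&&x_{i+\gamma}-x_i/p\ge\ell\quad(i\ge1).
\end{align*}
By lemma~\ref{moves}, the moves $M$ have $\ell\ge2\gamma+1$, except that $\ell=2\gamma$ for types (b) and (c). The moves $M^*$ have $\ell\le2\gamma+1$. The move $m$ requires $x_1\ge r/(p-1)$.

In the first three cases below, $1+\frac1p\le x_{i+1}-x_i\le p+1$ and $x_1\le p$. This gives (G2). With lemma~\ref{moves}(2), it also reduces the down moves to $m$ and the $M^*$.

\emph{1. $h$ even and $(p,r)\ne(2,2)$.} Take $\delta_i=0$. We have $r\le p-1$, so we only need $\ell\le2\gamma$ for $M^*$. This is clear if $n$ is even. If $n$ is odd, then $p=2$ and $M$ is odd. In that case $B(M)<0$, by \eqref{step} if $M>m+1$ and by \eqref{fB} if $M=m+1$.

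\emph{2. $h$ and $p$ odd.} Take $\delta_i=\frac12$. Every $n$ is odd, so types (b) and (c) do not occur. All the conditions hold, because $(1-\frac1p)x_1\ge1$.

\emph{3. $h$ odd and $p=2$.} Take $\delta$ of period $3$, with
\[ (\delta_1,\delta_2,\delta_3)=(\tfrac12,\tfrac34,\tfrac14),\ (0,1,\tfrac12),\ (1,\tfrac12,0)\quad\text{for }r=0,1,2. \]
Then $x_1\ge r$. The bounds $0\le\delta_i\le1$ settle the up moves with $\ell\ge2\gamma+2$ and the down moves with $\ell\le2\gamma$. If $n=2\gamma+1$, then $\gamma+1\equiv r-1\bmod3$. The conditions then reduce to $\delta_i+\delta_{\gamma+1-i}=1$ and $2\delta_{\gamma+1}\ge1+\delta_1$, which hold. Type (b) has $r=1$ and $x_1=1$, so it is allowed. Type (c) has $h$ even.

\emph{4. $h$ even and $p=r=2$.} Take $x_2=2$, and $x_i=2i$ for $i\ne2$. The jumps are at $\dots,-8,-6,-2,-2,4,4,12,16,\dots$, so (G2) holds with $\varsigma=2$.

For even $M$, both $A(M)$ and $B(M)$ are odd. For odd $M\ge m+3$, we have $A(M)\le A(M-1)-3$ and $B(M)<B(M-1)$. So $B(M)<0$ for $M\ge m+2$, and $A(M)<0$ for $M\ge m+3$. Hence each up move has $c_j\le0$, or $\ell\ge2\gamma+2$, or $(\ell,\gamma)=(4,2)$, and all of these are allowed. By lemma~\ref{moves}(2), each down move other than $m$ has $\gamma\ge2$ and $\ell\le2\gamma$, and has $\gamma\ge4$ if $\ell>4$. These are allowed too.
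\end{proof}

\begin{proof}[Proof of proposition \ref{gauge} when $k$ is resonant]
Call $M$ \emph{tight} if $C(M)=S$. Tight indices are records, and at least one is balanced. If $M''<M$ are tight, then $M-M''<p^{v(M)}$, so
\begin{equation}\label{period} (p+1)p^{v(M'')}\ \big|\ n_M-n_{M''}. \end{equation}
Let $M'$ be the least tight index. Put $n'=n_{M'}$, $P=(p+1)p^{v(M')}$ and $Q=P-n'$.

If $p=2$, then $M'$ is not of type (b). Indeed, $h$ would then be odd and $S=1$, whereas a balanced tight index would be even and would have $A$ even. So lemma~\ref{records} gives $n',Q\ge2$ for all $p$. For $p=2$ it gives either $Q\ge2n'$ or $(n',Q)=(4,2)$, and also $n'\equiv h\bmod2$.

\emph{The gauge.} Let $\chi$ be the $P$-periodic function that rises linearly from $0$ to $1$ on $[0,n']$ and falls linearly to $0$ on $[n',P]$. If $p=n'=2$, let it instead be constant on $[2,3]$ and on $[P-1,P]$, and fall linearly in between. Then
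\begin{align}
&\chi(x)+\chi(n_M-x)=1&&\text{for tight $M$},\label{x0}\\
&\chi(x)+\chi(-x/p)\le(1-\tfrac1p)x&&\text{for $x\ge0$},\label{x1}\\
&\text{the slopes of $\chi$ are at least $-\tfrac{p-1}{p+1}$}&&\text{if $\varsigma=1$ (strictly if $p=2$)}.\label{x2}
\end{align}
Here \eqref{x1} follows from $\frac1{n'}+\frac1{pQ}\le1-\frac1p$, and is checked directly when $p=n'=2$. For $x\ge0$ put $\omega(px)=-\omega(-x)=x-\chi(x)$.

Since $0\le\chi\le1$ and $x-\chi(x)\ge x/p$, we have $\omega(e+p(p+1))\ge\omega(e)+p$ and $\omega(e-3)\ge\omega(e)-4$. Together with \eqref{x2}, this gives (G2).

The left side of (G1) minus its right side is one of the following, where $x\ge0$:
\begin{align*}
\text{up: }&(\ell-c_j)-\chi(x)-\chi(\ell-x)&&e=-x,\ x\le\ell,\tag{E1}\\
&(\ell-c_j)+(p-1)x+\chi(x)-\chi(\ell+px)&&e=px\text{ or }-\ell-px,\tag{E2}\\
\text{down: }&-(\ell+c_j)+\chi(x)+\chi(\ell-x)&&e=px,\ x\le\ell,\tag{E3}\\
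&-(\ell+c_j)+(1-\tfrac1p)x-\chi(x)+\chi(\ell+\tfrac xp)&&e=-x\text{ or }p\ell+x.\tag{E4}
\end{align*}
By \eqref{cAB} and lemma~\ref{moves}, there are three kinds of moves.
\begin{itemize}
\item \emph{Ordinary} moves have $\ell-c_j\ge2$ (up) or $\ell+c_j\le0$ (down). The expressions are nonnegative by \eqref{x1} and $0\le\chi\le1$.
\item \emph{Tight} moves have $\ell=n_M$ for a tight $M$, and $|c_j|=\ell-1$. Use \eqref{x0} and \eqref{x1}.
\item \emph{Adjacent} moves are the $M^*-1$ with $M^*$ a tight move, when $\varsigma=1$. By \eqref{x2}, their expressions are at least those of $M^*$ for the same $x$.
\end{itemize}
So $\omega$ is a gauge.

\emph{Case \textup{(II)}.} Suppose that the largest tight index is unbalanced or has $n=2$. By lemma~\ref{records}, the only balanced tight index is $m+1$, and $n_{m+1}=2$. If $p=2$, then $\varsigma=2$. So (G2) is strict at $0$, and (II) holds.

\emph{Case \textup{(I)}.} Otherwise let $M$ be the largest tight index, and put $x_0=n/2\ge\frac32$. Then $\chi(x_0)=\frac12$ by \eqref{x0}. By \eqref{period} and lemma~\ref{records}, every tight move other than $M$ and $M^*$ has $\ell<x_0$. If it is a down move, then even $(p-1)(x_0-\ell)\ge2$.

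We also need that \eqref{x1} is strict at $x_0$. This follows from $\chi(-x_0/p)\le x_0/2p$, unless $p=2$ and $n\le4$. In that case $n=n'$ and $Q\ge6$, which suffices.

Now take $e\in\{-x_0,px_0\}$, and leave out the two exceptions in (I).
\begin{itemize}
\item (E1) occurs only for ordinary moves, and is at least $\frac12$.
\item (E2) is positive, because $x>0$ for tight moves.
\item For ordinary moves, (E3) and (E4) are at least $\frac14$.
\item For tight and adjacent moves, (E4) with $x=x_0$ is positive, because \eqref{x1} is strict there.
\item For tight moves, (E4) with $\ell+\frac xp=x_0$ is at least $(p-1)(x_0-\ell)-\frac32>0$.
\item For adjacent moves, the remaining expressions are at least $\frac12-\frac1p$. If $p=2$, they are positive because \eqref{x2} is strict.
\end{itemize}
Finally, at these two points $\omega(e+p(p+1))>\omega(e)+p$, and $\omega(e)-\omega(e-d)\le d+\frac12$ for $0\le d\le3$. So (G2) is strict, using the strict form of \eqref{x2} when $p=2$ and $\varsigma=1$. This proves (I).
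\end{proof}

\end{document}
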